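# Entropy convexity characterizes the strong energy condition on Lipschitz spacetimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** McCann proved that, on a smooth globally hyperbolic spacetime, timelike lower Ricci bounds are equivalent to displacement convexity of the entropy. We prove this equivalence for locally Lipschitz metrics and weights, with curvature understood as a distribution. No non-branching hypothesis is needed: the curvature bound forces uniqueness of optimal maps and of geodesics of measures. We also answer a uniqueness question left open in McCann's paper, and obtain weak convexity between all causally related, compactly supported measures of finite entropy.

## 1. Introduction

### Setting

Let $M$ be a smooth connected manifold of dimension $n\ge2$. Let $g$ be a time-oriented, **locally Lipschitz** metric of signature $(+,-,\dots,-)$. We assume global hyperbolicity: causal diamonds are compact, and no inextendible causal curve stays in a compact set.

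Fix a locally Lipschitz function $V$ and put $m=e^{-V}\mathrm{vol}_g$. Fix $K\in\mathbb R$, $N\in[n,\infty)$ and $q\in(0,1)$. If $N=n$, we take $V=0$ and omit all terms containing $1/(N-n)$. In charts, the components of
$$\mathrm{Ric}^{N,V}=\mathrm{Ric}+\nabla^2V-\frac{dV\otimes dV}{N-n},\qquad S=\mathrm{Ric}^{N,V}-Kg$$
belong to $W^{-1,\infty}_{\rm loc}$, so they can be multiplied by Lipschitz functions. The energy condition is

> **(SEC)** $S(X,X)$ is a nonnegative distribution for every smooth timelike vector field $X$ on an open subset of $M$.

Let $\ell$ be the time separation, with $\ell=\ell^q=-\infty$ off the causal relation. For probability measures put
$$\ell_q(\mu_0,\mu_1)^q=\sup_\pi\int\ell^q\,d\pi ,$$
where $\pi$ ranges over *causal* couplings, those concentrated on $\{\ell\ge0\}$. Maximizers are *optimal*. A coupling is *chronological* if it is concentrated on $\{\ell>0\}$. A pair $(\mu_0,\mu_1)$ is:

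- *admissible* if it has a causal coupling, and $\ell^q\le a\oplus b$ on the product of the supports for some real-valued $a\in L^1(\mu_0)$, $b\in L^1(\mu_1)$;
- *timelike dualizable* [CM] if it is admissible and some optimal coupling is chronological;
- *$q$-separated* [Mc] if the supports are compact and carry lower semicontinuous functions $u,w$ with $u\oplus w\ge\ell^q/q$, whose equality set lies in $\{\ell>0\}$ and contains the support of a coupling.

In the last case, the optimal couplings are exactly those concentrated on the equality set.

A *$q$-geodesic* is a curve of probability measures with $\ell_q(\mu_s,\mu_t)=(t-s)\ell_q(\mu_0,\mu_1)\in(0,\infty)$ for $0\le s<t\le1$. Let $\mathrm{Geo}$ be the set of future timelike maximizers $\gamma:[0,1]\to M$ of constant $g$-speed, and write $e_t(\gamma)=\gamma_t$. A *plan* is a probability measure $\eta$ on $\mathrm{Geo}$. It is *optimal* if $(e_0,e_1)_\#\eta$ is optimal.

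The entropy is $E(\rho m)=\int\rho\log\rho\,dm$ when the positive part is integrable, and $E=+\infty$ for all other measures. For $0<t<1$ and $\kappa<\pi^2$ let $\sigma^t_\kappa=\sin(t\sqrt\kappa)/\sin\sqrt\kappa$, with the usual meaning for $\kappa\le0$. Put $\sigma^t_{-\infty}=0$, and $\sigma^t_\kappa=\infty$ for $\kappa\ge\pi^2$.

Writing $E_t=E(\mu_t)$, the convexity inequality is
$$E_t''\ge\frac1N(E_t')^2+K\int\ell^2\,d\pi .\tag{1}$$
Its integrated form is
$$e^{-E_t/N}\ge\sigma_\kappa^{1-t}e^{-E_0/N}+\sigma_\kappa^{t}e^{-E_1/N}\quad(0<t<1),\qquad \kappa=\frac1N\int K\ell^2\,d\pi .\tag{2}$$

### Previous results

For smooth $g$ and $V\in C^2$, McCann [Mc, Corollary 6.6, Remark 6.7, Theorem 8.5] characterized (SEC) by convexity along $q$-geodesics with $q$-separated endpoints. For timelike dualizable endpoints he obtained convexity along one geodesic. He left open whether such endpoints can also have non-chronological optimal couplings [Mc, before Corollary 7.5]. Mondino and Suhr [MS] independently found a related characterization, and Braun and Ohta [BO] treated smooth Finsler spacetimes. Cavalletti and Mondino [CM] used this convexity to define the synthetic conditions $\mathsf{TCD}^e_q(K,N)$ and $\mathsf{wTCD}^e_q(K,N)$. Braun [Br] introduced the Rényi version $\mathsf{TCD}_q(K,N)$.

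Below $C^2$, the results known to me go only from analytic to synthetic bounds.

- Braun and Calisti [BC] treated $C^1$ and $C^{1,1}$ metrics.
- For Lipschitz metrics, Braun and Sálamo Candal [BS] proved that (SEC) implies the timelike measure contraction property. They obtain the curvature-dimension condition under an additional non-branching hypothesis, which they conjecture to hold automatically.
- Mondino, Ryborz and Sämann [MRS] proved $\mathsf{wTCD}^e_q$ for suitable uniform limits of smooth metrics with a common timelike Ricci bound, and $\mathsf{TCD}^e_q$ for classes of impulsive waves.

In Riemannian signature, the equivalence of distributional and synthetic bounds is due to Mondino and Ryborz [MR].

### New results

**Theorem 1.** *The following are equivalent.*

(a) *(SEC) holds.*

(b) *For every timelike dualizable pair with finite entropies, (2) holds for every $q$-geodesic joining the pair and every optimal coupling $\pi$.*

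(c) *For every $q$-separated pair with bounded densities, (2) holds for some $q$-geodesic joining the pair and some optimal coupling $\pi$.*

By the definitions, (b) $\Rightarrow\mathsf{TCD}^e_q(K,N)\Rightarrow\mathsf{wTCD}^e_q(K,N)\Rightarrow$ (c). So on Lipschitz spacetimes both synthetic conditions are equivalent to (SEC). In particular, they do not depend on $q$.

Put $\tau^t(\theta)=t^{1/N}\big(\sigma^t_{K\theta^2/(N-1)}\big)^{1-1/N}$. For a plan with endpoint densities $\rho_0,\rho_1$, define
$$R_t(\gamma)=\Big[\tau^{1-t}(\theta)\rho_0(\gamma_0)^{-1/N}+\tau^t(\theta)\rho_1(\gamma_1)^{-1/N}\Big]^N,\qquad\theta=\ell(\gamma_0,\gamma_1).$$

**Theorem 2.** *Assume (SEC). Let $(\mu_0,\mu_1)$ be admissible, with $\mu_0\ll m$.*

(i) *All optimal couplings have the same restriction to $\{\ell>0\}$, and this restriction is induced by a map.*

(ii) *If the pair is timelike dualizable, it has exactly one optimal coupling $\pi$, one optimal plan $\eta$ and one $q$-geodesic $\mu_t=(e_t)_\#\eta$. For $t<1$, $\mu_t=\rho_tm$ is absolutely continuous. Whenever $\mu_t\ll m$, the map $e_t$ is injective on a set of full $\eta$-measure.*

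(iii) *If moreover $\mu_1\ll m$, then for every $t\in(0,1)$,*
$$\rho_t(\gamma_t)\,R_t(\gamma)\le1\qquad\text{for $\eta$-a.e. }\gamma.\tag{3}$$
*If all $E_t$ are finite and $K\ell^2\in L^1(\pi)$, then (1) holds distributionally on $(0,1)$. This includes all compactly supported endpoints of finite entropy.*

Part (ii) answers McCann's question. It also gives timelike *essential* non-branching, the almost-everywhere form of the conjecture in [BS]. Since (SEC) persists when $N$ increases, integrating (3) gives $\mathsf{TCD}_q(K,N)$ without the extra hypothesis of [BS]. We do not claim that individual geodesics never branch.

**Theorem 3.** *Assume (SEC). Let $\mu_0,\mu_1$ have compact supports, finite entropies and a causal coupling. Then there is a probability measure $\eta$ on affinely parametrized maximizing causal geodesics, possibly null or constant, such that $\pi=(e_0,e_1)_\#\eta$ is an optimal coupling of $\mu_0,\mu_1$ and $\mu_t=(e_t)_\#\eta$ satisfies (2).*

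Theorem 3 cannot hold for every such $\eta$. In null coordinates on two-dimensional Minkowski space, take the uniform measures on $[0,1]^2$ and $[2,3]\times[0,1]$. Every causal coupling has zero cost and is optimal. The coupling $(u,w)\mapsto(3-u,w)$ has a singular midpoint.

### Methods and credit

Section 3 constructs plans by smoothing the metric. It is a variant of arguments in [CG+, BS].

The first new step is a Sobolev estimate for the transport velocity (Section 4). It combines d'Alembert comparison as in [BB+], the ellipticity exploited in [BG+], and a double obstacle problem. Gigli and Mosconi [GM] used such a problem to regularize Kantorovich potentials in positive signature. The logarithmic estimate of Crippa and De Lellis [CD] then excludes branching, and uniqueness follows by the method of [Gi, CH].

The second new step is the converse implication (Section 7), which uses neither Jacobi fields nor a heat flow. We compare the entropy along a short geodesic with the entropy relative to a strongly log-concave bump, and obtain an integrated Bochner inequality. The test pairs are supplied by a chain argument adapted from [BPP, KeS].

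## 2. Preliminaries

Fix a smooth complete Riemannian metric $h$. We write $|\cdot|$ for its norm or for a coordinate norm, and $|v|_g=\sqrt{g(v,v)}$. In charts we write $m=\omega\,dx$, where $\omega$ is positive and locally Lipschitz.

**Causality** [ChG, Sä, KS]. The relation $\le$ is a closed partial order, and the chronological relation $\ll$ is the open set $\{\ell>0\}$. The function $\ell$ satisfies the reverse triangle inequality, and is finite and continuous on $\{\ell\ge0\}$. Causally related points are joined by maximizers. The set $J(X,Y)=J^+(X)\cap J^-(Y)$ is compact for compact $X,Y$. Causal curves in a compact set have uniformly bounded $h$-length.

**Geodesics** [LLS, Theorem 1.1, Proposition 1.2 and Section 3]. A maximizer of positive length is timelike. With constant $g$-speed, it is $C^{1,1}$ and solves the geodesic equation in Filippov's sense. Such solutions are stable under limits. In charts they satisfy
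$$|\ddot\gamma|\le C|\dot\gamma|^2,\tag{4}$$
where $C$ bounds the Christoffel symbols.

By (4) and the length bound, geodesics in a compact set are precompact in $C^1$. Write $\mathrm{Geo}(\Gamma)$ for the curves in $\mathrm{Geo}$ with endpoints in $\Gamma$. This set is $C^1$-compact if $\Gamma\subset\{\ell>0\}$ is compact. By measurable selection, every chronological optimal coupling of an admissible pair lifts to a plan. The marginals of this plan form a $q$-geodesic, by the reverse triangle inequality for $\ell_q$. In particular, (b) implies (c) in Theorem 1.

**The Lagrangian** [Mc, Lemma 3.1]. The function $L(x,v)=-|v|_g^q/q$ is convex on the future cone. Its Legendre transform is $H(x,p)=-|p|_g^{q'}/q'$ on past timelike covectors, where $1/q+1/q'=1$. On the open cones, $D_vL$ and $D_pH$ are mutually inverse, and $D_v^2L$ and $D_p^2H$ are positive definite.

The least action from $x$ to $y$ in time $t$ is
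$$c_t(x,y)=-t^{1-q}\ell(x,y)^q/q\in(-\infty,0]\cup\{+\infty\}.$$
It is lower semicontinuous, and
$$c_{s+t}(x,y)\le c_s(x,z)+c_t(z,y).\tag{5}$$
If $x\ll y$, equality holds exactly when $\ell(x,z)=\frac{s}{s+t}\ell(x,y)$ and $\ell(z,y)=\frac t{s+t}\ell(x,y)$.

Each $\gamma\in\mathrm{Geo}$ minimizes the action. If $g$ is differentiable at $\gamma_t$ for a.e. $t$, dominated convergence justifies the first variation formula, and gives
$$\nabla_{\dot\gamma}\dot\gamma=0\quad\text{for a.e. }t.\tag{6}$$

**Lemma 2.1.** *Let $\Gamma\subset\{\ell>0\}$ be compact. In charts, uniformly for $\gamma\in\mathrm{Geo}(\Gamma)$ and small $\xi,\xi'$,*
$$c_1(\gamma_0+\xi,\gamma_1+\xi')\le c_1(\gamma_0,\gamma_1)-D_vL(\dot\gamma_0)\xi+D_vL(\dot\gamma_1)\xi'+C(|\xi|+|\xi'|)^{3/2}.$$
*In particular, $\ell$ is locally Lipschitz on $\{\ell>0\}$.*

*Proof.* Put $r=(|\xi|+|\xi'|)^{1/2}$, and add $(1-s/r)\xi$ to $\gamma_s$ for $s\in[0,r]$. The velocity changes by at most $r$, so it remains uniformly timelike. On this interval, $L$ changes by $-D_vL(\dot\gamma_0)\xi/r+O(r^2)$. Make the corresponding change on $[1-r,1]$ and integrate. ∎

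Call $\Gamma\subset\{\ell\ge0\}$ *monotone* if $\sum c_1(x_i,y_i)\le\sum c_1(x_{i+1},y_i)$ for every finite cyclic family in $\Gamma$. We use three facts.

**(T1)** An admissible pair has optimal couplings, by tightness and uniform integrability. Each is concentrated on a $\sigma$-compact monotone set. This follows from [BGMS, Theorem 1], applied to the nonnegative Borel cost $a\oplus b-\ell^q$.

**(T2)** Suppose the marginals are supported in compact sets $X,Y$ with $X\times Y\subset\{\ell>0\}$. The cost is then continuous, so couplings concentrated on monotone sets are optimal. There are continuous $a,b$ with $b(y)-a(x)\le c_1(x,y)$ on $X\times Y$, with equality on the support of every optimal coupling [Vi, Theorem 5.10].

**(T3)** If $\Gamma\subset\{\ell>0\}$ is $\sigma$-compact and monotone, so is $\Gamma_{s,t}=(e_s,e_t)(\mathrm{Geo}(\Gamma))$ for $s<t$. To see this, insert
$$c_1(\gamma^{i+1}_0,\gamma^i_1)\le c_s(\gamma_0^{i+1},\gamma_s^{i+1})+c_{t-s}(\gamma_s^{i+1},\gamma_t^i)+c_{1-t}(\gamma_t^i,\gamma_1^i)$$
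in the monotonicity inequality for $\Gamma$, and cancel the outer terms.

**Lemma 2.2.** *Suppose all optimal couplings of an admissible pair are chronological. If $(\mu_t)$ is a $q$-geodesic joining the pair and $T\subset[0,1]$ is countable, some optimal plan has marginal $\mu_t$ for every $t\in T$.*

*Proof.* First let $T=\{0=t_0<\dots<t_k=1\}$. Glue nearly optimal couplings of consecutive measures, and take a weak limit on the closed set $\{x_0\le\dots\le x_k\}$.

On this set, $\sum_i c_{t_i-t_{i-1}}(x_{i-1},x_i)$ is continuous and lies between $c_1(x_0,x_k)$ and $0$. It is therefore uniformly integrable, and its integral in the limit is $-\ell_q(\mu_0,\mu_1)^q/q$. Hence the law of $(x_0,x_k)$ is optimal, thus chronological, and the sum equals $c_1(x_0,x_k)$ almost surely. Concatenating measurably chosen maximizers gives the plan.

For infinite $T$, take a weak limit of the plans for finite subsets. These are tight because their endpoint marginals are fixed. The limiting endpoint coupling is optimal, hence chronological, so the limit is concentrated on $\mathrm{Geo}$. ∎

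## 3. Plans with density bounds

In Sections 3–5 we assume (SEC). This hypothesis is invariant under time reversal.

**Lemma 3.1** (cf. [CG+]). *Let $U\subset M$ be open and relatively compact. Near $\overline U$ there are smooth $(g_j,V_j)$ converging uniformly to $(g,V)$, with uniformly bounded first derivatives, such that every $g_j$-causal vector $v$ is $g$-timelike and satisfies*
$$\mathrm{Ric}_{g_j}^{N,V_j}(v,v)\ge Kg_j(v,v)-\varepsilon_j|v|^2 .$$
*Here $\varepsilon_j$ are functions with $0\le\varepsilon_j\le C$ and $\varepsilon_j\to0$ in $L^1(U)$.*

*Proof.* Call a family indexed by $\delta\downarrow0$ *negligible* if it is bounded in $L^\infty$ and tends to zero in $L^1$. Write $u=(g,V)$, and let $D$ be the connection of $h$. Then
$$S[u]=A_2(u)D^2u+A_1(u,Du)$$
with smooth $A_1,A_2$. Take a finite partition of unity $\chi_i$ near $\overline U$, subordinate to charts. Let $u^i_\delta=u*\theta_\delta$ be the componentwise mollification in chart $i$, with $\theta_\delta\ge0$. Put
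$$u_\delta=\sum_i\chi_iu^i_\delta-(\Lambda\delta h,0).$$

We have $u^i_\delta-u=O(\delta)$. By Lebesgue differentiation, $Du_\delta^i-Du$ and $\delta D^2u^i_\delta$ are negligible. Since $\sum\chi_i=1$, it follows that $D^2u_\delta-\sum\chi_iD^2u^i_\delta$ is negligible. Hence so is
$$S[u_\delta]-\sum_i\chi_i\big(A_2(u)D^2u_\delta^i+A_1(u,Du)\big).$$

For Lipschitz $a$ and bounded $f$,
$$\big[a\,\partial(f*\theta_\delta)-(a\,\partial f)*\theta_\delta\big](x)=\int f(y)\,\partial_y\big[(a(y)-a(x))\theta_\delta(x-y)\big]dy .$$
The kernel has mean zero, is $O(\delta^{-n})$, and is supported in $B_\delta(x)$. So this commutator is negligible too. We conclude that $S[u_\delta]-\sum\chi_i\,(S[u]*\theta_\delta)$ is negligible. Let $\varepsilon_\delta$ be its norm.

Fix $\Lambda$ large. Then a $g_\delta$-causal vector $v$ at $x\in\operatorname{spt}\chi_i$, extended with constant components, is $g$-timelike on $B_{2\delta}(x)$. By (SEC), $(S[u]*\theta_\delta)_x(v,v)\ge0$. Take $\delta=\delta_j\to0$. ∎

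**Proposition 3.2.** *Let $X,Y$ be compact, with $X\times Y\subset\{\ell>0\}$. There is $\alpha=\alpha(X,Y)$ with the following property. Any probability measures $\mu_0\le Am$ on $X$ and $\mu_1$ on $Y$ are joined by an optimal plan $\eta$ with*
$$(e_t)_\#\eta\le A(1-t)^{-\alpha}m\qquad(0\le t<1).\tag{7}$$
*If $\mu_1$ also has bounded density, we can require in addition that*
$$(e_t)_\#(R_t\eta)\le m\qquad(0<t<1).\tag{8}$$

*Proof.* It suffices to treat two bounded densities. For general $\mu_1$, enlarge $Y$ slightly and approximate $\mu_1$ weakly. Both optimality and (7) pass to the limit.

*Approximation.* Choose finite sets $F,F'$ with $J(X,Y)\subset I^+(F)\cap I^-(F')$. Let $U$ be the component of this open set that contains the connected set $J(X,Y)$, and apply Lemma 3.1.

The set $U$ is causally convex, and $g_j$-causal curves are $g$-causal. So $(U,g_j)$ is non-imprisoning with relatively compact diamonds, and hence globally hyperbolic.

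Its time separation $\ell_j$ converges to $\ell$ uniformly on $X\times Y$. The upper bound follows from the bound on $h$-lengths. The lower bound follows by testing with the uniformly timelike family $\mathrm{Geo}(X\times Y)$. Estimate (4) holds uniformly in $j$. Thus the $g_j$-maximizers from $X$ to $Y$ are precompact in $C^1$, and their limits as $j\to\infty$ lie in $\mathrm{Geo}$.

*The smooth estimate.* Put $m_j=e^{-V_j}\mathrm{vol}_{g_j}$. We use the following facts from [Mc, Lemmas 4.4 and 5.7, Corollaries 5.9 and 5.11, Proposition 6.1]. The $g_j$-optimal plan $\eta_j$ from $\mu_0$ to $\mu_1$ has marginals $\rho^j_tm_j$. Along almost every curve there is an invertible matrix $\mathsf A_t$ of Jacobi fields, with $\mathsf A_0=I$ and $D_v^2L\cdot\mathsf A_0'$ symmetric. For each $t$, almost surely,
$$\rho_0^j(\gamma_0)=\rho^j_t(\gamma_t)\mathcal J_t,\qquad\mathcal J_t=e^{V_j(\gamma_0)-V_j(\gamma_t)}\det\mathsf A_t .$$

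Use a parallel orthonormal frame whose zeroth vector is proportional to $\dot\gamma$. In this frame, $\mathsf P=D^2_vL$ is a constant positive multiple of $\mathrm{diag}(1-q,1,\dots,1)$. The curvature matrix $\mathsf R$ is symmetric, with vanishing zeroth row and column, so it commutes with $\mathsf P$. Therefore $\mathsf B=\mathsf P^{1/2}\mathsf A'\mathsf A^{-1}\mathsf P^{-1/2}$ solves $\mathsf B'+\mathsf B^2+\mathsf R=0$. It is symmetric initially, hence for all $t$.

Put $\beta=\sum_{i\ge1}\mathsf B_{ii}-dV_j(\dot\gamma)$. The Riccati equation and Cauchy–Schwarz give
$$\mathsf B_{00}'+\mathsf B_{00}^2\le0,\qquad\beta'+\frac{\beta^2}{N-1}+\mathrm{Ric}^{N,V_j}_{g_j}(\dot\gamma,\dot\gamma)\le0 .$$
Thus $\mathcal J=zy^{N-1}$, where $z,y>0$, $z(0)=y(0)=1$, the function $z$ is concave, and
$$y''+\frac{K\ell_j(\gamma_0,\gamma_1)^2}{N-1}\,y\le C\varepsilon_j(\gamma_t)\,y.\tag{9}$$

In particular $y''\le\lambda^2y$, with $\lambda>0$ independent of $j$ and of the measures. Comparison gives
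$$y(t)\ge\frac{\sinh\lambda(1-t)}{\sinh\lambda(1-s)}\,y(s)\quad(s<t),\qquad y(t)\ge\frac{\sinh\lambda t}{\sinh\lambda s}\,y(s)\quad(s>t).$$
Hence $\max y\le C_t\,y(t)$ for $0<t<1$. With $\alpha=1+(N-1)\lambda\coth\lambda$, we also get $\mathcal J_t\ge(1-t)^\alpha$ and $\mathcal J_t\ge t^\alpha\mathcal J_1$. Therefore
$$\rho_t^j\le\min\big\{(1-t)^{-\alpha}\|\rho_0^j\|_\infty,\ t^{-\alpha}\|\rho_1^j\|_\infty\big\}.\tag{10}$$
A subsequence of $\eta_j$ converges to a $g$-optimal plan $\eta$, and (10) gives (7).

*The sharp estimate.* Put $\Delta_j(\gamma)=\int_0^1\varepsilon_j(\gamma_s)\,ds$. By (10),
$$\int\Delta_j\,d\eta_j\le C\|\varepsilon_j\|_{L^1}\to0.$$
Fix $t\in(0,1)$ and $\kappa_0<\pi^2$, and put $\kappa=\min\{K\ell_j^2/(N-1),\kappa_0\}$. The Dirichlet Green function of $-d^2/ds^2-\kappa$ on $[0,1]$ is nonnegative and uniformly bounded. So (9) and $\max y\le C_ty(t)$ give
$$(1+C\Delta_j)\,y(t)\ge\sigma_\kappa^{1-t}y(0)+\sigma^t_\kappa y(1).$$
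Let $R^j_t$ be defined like $R_t$, using $\rho^j_0,\rho^j_1$ and this truncated $\kappa$. Concavity of $z$ and Hölder's inequality yield $\rho_t^j(\gamma_t)R_t^j\le(1+C\Delta_j)^{N-1}$. Hence
$$(e_t)_\#\big((1+C\Delta_j)^{1-N}R_t^j\,\eta_j\big)\le m_j .$$

Replace $R^j_t$ by $\min\{R^j_t,k\}$, test against a nonnegative continuous function, and let $j\to\infty$. This limit is justified by Lusin's theorem: the endpoint marginals are fixed, so $\rho_0(\gamma_0)$ and $\rho_1(\gamma_1)$ agree with positive continuous functions outside sets of uniformly small measure. Finally let $k\uparrow\infty$ and $\kappa_0\uparrow\pi^2$ to obtain (8). ∎

## 4. Sobolev regularity of the velocity

Let $X,Y,a,b$ be as in (T2). Let $\mathcal G$ be the compact set of $\gamma\in\mathrm{Geo}(X\times Y)$ with $b(\gamma_1)-a(\gamma_0)=c_1(\gamma_0,\gamma_1)$.

**Proposition 4.1.** *Fix $\bar\gamma\in\mathcal G$ and $\bar t\in(0,1)$. There are an open interval $I\ni\bar t$, a coordinate ball $B'$ about $\bar z=\bar\gamma_{\bar t}$, and vector fields $v_t$ with $\sup_{t\in I}\|v_t\|_{W^{1,2}(B')}<\infty$, with the following property. For every $t\in I$ and a.e. $z\in B'$, each $\gamma\in\mathcal G$ with $\gamma_t=z$ has $\dot\gamma_t=v_t(z)$.*

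*Proof.* Define
$$\varphi_t(z)=\min_{x\in X}\,[a(x)+c_t(x,z)],\qquad\psi_t(z)=\max_{y\in Y}\,[b(y)-c_{1-t}(z,y)].$$
By (5), $\psi_t\le\varphi_t$, with equality at $\gamma_t$ for every $\gamma\in\mathcal G$. An *incoming ray* at $(t,z)$ is a constant-speed maximizer on $[0,t]$ from a minimizing $x$ to $z$. An *outgoing ray* is one on $[t,1]$ from $z$ to a maximizing $y$.

*Step 1: the gradients are nearly constant.* Any extremizers $x,y$ at $(\bar t,\bar z)$ satisfy
$$c_{\bar t}(x,\bar z)+c_{1-\bar t}(\bar z,y)=b(y)-a(x)\le c_1(x,y).$$
So equality holds in (5), and $x\ll\bar z\ll y$. Any incoming ray followed by any outgoing ray then belongs to $\mathrm{Geo}$, and is therefore $C^1$. Consequently all these rays have the same velocity $\bar v$ at $\bar z$.

Using $\bar\gamma_0$ as a competitor shows that $\varphi$ is upper semicontinuous at $(\bar t,\bar z)$. Since $c$ is lower semicontinuous, minimizing points for $(t,z)\to(\bar t,\bar z)$ accumulate only at minimizing points for $(\bar t,\bar z)$. The same holds for maximizing points.

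Choose a small interval $I\Subset(0,1)$ about $\bar t$ and a small ball $B$ about $\bar z$. All extremizers for $(t,z)\in I\times\overline B$ then lie in compact sets $X'\subset X$ and $Y'\subset Y$, with $X'\times\overline B$ and $\overline B\times Y'$ contained in $\{\ell>0\}$. By $C^1$-compactness, the velocities at $z$ of all rays tend to $\bar v$ as $(t,z)\to(\bar t,\bar z)$.

By Lemma 2.1, $\varphi_t$ and $\psi_t$ are uniformly Lipschitz on $\overline B$. At points of differentiability, the same lemma shows that all incoming rays $\gamma^-$ and outgoing rays $\gamma^+$ satisfy
$$\dot\gamma^-_t=D_pH(z,d\varphi_t),\qquad\dot\gamma_t^+=D_pH(z,d\psi_t).\tag{11}$$
Shrinking $I$ and $B$ thus makes both gradients as close as we wish to $\bar p=D_vL(\bar z,\bar v)$.

*Step 2: a uniformly elliptic operator.* Let $F(z,p)=\omega(z)D_pH(z,p)$. Let $F_1(z,p)$ be its first-order Taylor polynomial in $p$ at $\bar p$. Take a smooth compactly supported cutoff $\chi$ equal to $1$ on the unit ball, and put
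$$\mathcal A=F_1+\chi\big((p-\bar p)/r\big)(F-F_1).$$
Then $D_p\mathcal A=D_pF(z,\bar p)+O(r)$. For fixed small $r$, for $z,z'$ near $\bar z$, and for all $p,p'\in\mathbb R^n$,
$$\begin{aligned}(\mathcal A(z,p)-\mathcal A(z,p'))\cdot(p-p')&\ge c|p-p'|^2,\\ |\mathcal A(z,p)-\mathcal A(z',p')|&\le C|p-p'|+C(1+|p|)|z-z'|.\end{aligned}\tag{12}$$
Shrink $I$ and $B$ so that $\mathcal A=F$ on both gradients. Write $\mathcal Lw=-\operatorname{div}\mathcal A(z,dw)$, with the coordinate divergence.

*Step 3: comparison.* We claim that, weakly on $B$ and with $\Lambda$ independent of $t\in I$,
$$\mathcal L\psi_t\le\Lambda,\qquad\mathcal L\varphi_t\ge-\Lambda.\tag{13}$$

Let $\nu_0=m|_B/m(B)$. Let $\nu_1$ be its image under a Borel choice of maximizing point $y(z)\in Y'$. The inequality $b(y)-\psi_t(z)\le c_{1-t}(z,y)$ is an equality for this coupling, and hence for every optimal coupling of $\nu_0,\nu_1$.

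The plan $\eta$ from Proposition 3.2 therefore consists of outgoing rays, reparametrized on $[0,1]$. For $0\le f\in C_c^\infty(B)$, (7) gives
$$\int f(\gamma_s)\,d\eta\le(1-s)^{-\alpha}\int f\,d\nu_0,$$
with equality at $s=0$. Differentiating at $s=0$ and using (11), we get
$$(1-t)\int df\big(D_pH(z,d\psi_t)\big)\,dm\le\alpha\int f\,dm .$$
This is the first inequality in (13). Time reversal gives the second.

*Step 4: a regular function between the potentials.* Let $\vartheta(s)=\min\{s_+,1\}$. For $\epsilon>0$, solve
$$\mathcal Lw=\Lambda\,\vartheta\Big(\frac{\psi_t-w}\epsilon\Big)-\Lambda\,\vartheta\Big(\frac{w-\varphi_t}\epsilon\Big),\qquad w\in\varphi_t+W^{1,2}_0(B).$$
The right side is Lipschitz and nonincreasing in $w$. By (12), the equation is given by a Lipschitz, strongly monotone operator, so it has a solution.

On $\{w>\varphi_t+\epsilon\}$ the right side equals $-\Lambda$. Test the equation and (13) with $(w-\varphi_t-\epsilon)_+$ and subtract. By (12), this test function vanishes. The same argument applies to $(\psi_t-\epsilon-w)_+$. Hence
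$$\psi_t-\epsilon\le w\le\varphi_t+\epsilon,\qquad|\mathcal Lw|\le\Lambda .$$

Testing with $w-\varphi_t$ bounds $w$ in $W^{1,2}(B)$. Let $B'$ be the concentric ball of half the radius. The interior difference-quotient estimate under (12) gives
$$\|w\|_{W^{2,2}(B')}\le C\big(1+\|w\|_{W^{1,2}(B)}+\|\mathcal Lw\|_{L^2(B)}\big)\le C',$$
uniformly in $t$ and $\epsilon$. Letting $\epsilon\to0$ along a subsequence yields $w_t\in W^{2,2}(B')$ with the same bound and with $\psi_t\le w_t\le\varphi_t$.

On $\{\psi_t=\varphi_t\}$ we have $dw_t=d\varphi_t$ almost everywhere. By (11) and (12), the fields $v_t=\omega^{-1}\mathcal A(z,dw_t)$ have the required properties. ∎

**Corollary 4.2.** *Let $\eta$ be a plan on $\mathcal G$ whose marginal densities are bounded, locally uniformly in $t\in(0,1)$. For each $s\in(0,1)$, the curve $\gamma$ is $\eta$-almost surely determined by $\gamma_s$.*

*Proof.* Embed $M$ smoothly in a Euclidean space. Fix a compact interval $I\subset(0,1)$ containing $s$.

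A $W^{1,2}$ function $v$ on a ball satisfies $|v(z)-v(z')|\le|z-z'|(k(z)+k(z'))$ off a null set. Here $k$ is a multiple of the maximal function of $|Dv|$, so $\|k\|_{L^2}\le C\|Dv\|_{L^2}$.

Cover the compact set $\{(t,\gamma_t):t\in I,\gamma\in\mathcal G\}$ by finitely many neighbourhoods from Proposition 4.1. Sufficiently close points lie in a common neighbourhood. For other pairs of points, use the uniform bound on velocities. For each $t\in I$ we obtain $k_t\ge0$ with $\int k_t\,dm\le C$ and
$$|\dot\gamma_t-\dot{\tilde\gamma}_t|\le|\gamma_t-\tilde\gamma_t|\,\big(k_t(\gamma_t)+k_t(\tilde\gamma_t)\big),$$
whenever $\gamma,\tilde\gamma\in\mathcal G$ avoid a certain $m$-null set at time $t$.

Disintegrate $\eta$ over $e_s$ as $(\eta_z)$, and put $\Theta=\int\eta_z\otimes\eta_z\,d(e_s)_\#\eta(z)$. Both marginals of $\Theta$ equal $\eta$. For every $t\in I$ and $\delta>0$, the density bound gives
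$$\int\frac{|\dot\gamma_t-\dot{\tilde\gamma}_t|}{\delta+|\gamma_t-\tilde\gamma_t|}\,d\Theta\le2\int k_t\,d(e_t)_\#\eta\le C .$$
Since $\gamma_s=\tilde\gamma_s$ almost surely, integration in time yields
$$\int\log\big(1+|\gamma_t-\tilde\gamma_t|/\delta\big)\,d\Theta\le C.$$
Let $\delta\to0$. Then $\gamma_t=\tilde\gamma_t$ almost surely, for each $t\in I$. As $I$ is arbitrary and the curves are continuous, almost every $\eta_z$ is a Dirac mass. ∎

## 5. Uniqueness and convexity

**Proposition 5.1.** *Let $\Gamma\subset\{\ell\ge0\}$ be $\sigma$-compact and monotone, and put $\Gamma^+=\Gamma\cap\{\ell>0\}$.*

(i) *For $m$-a.e. $x\in\mathrm{pr}_1\Gamma^+$, exactly one $y$ satisfies $(x,y)\in\Gamma$.*

(ii) *For each $t\in[0,1]$ and $m$-a.e. $z$, at most one $\gamma\in\mathrm{Geo}(\Gamma^+)$ has $\gamma_t=z$.*

*Proof.* Suppose a set of points of positive measure has two partners in $\Gamma^+$. By a countable covering, inner regularity and measurable selection, we find:

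- a compact set $X$ with $m(X)>0$;
- disjoint compact sets $Y_1,Y_2$ with $X\times Y_i\subset\{\ell>0\}$;
- Borel maps $T_i:X\to Y_i$ whose graphs lie in $\Gamma$.

Let $\mu=m|_X/m(X)$, and let $\eta_i$ be the plan of Proposition 3.2 from $\mu$ to $(T_i)_\#\mu$. The coupling $\frac12\sum_i(\mathrm{id},T_i)_\#\mu$ is optimal by (T2). The plan $\frac12(\eta_1+\eta_2)$ has the same endpoint marginals and no greater $c_1$-cost. So it is optimal, and Corollary 4.2 applies to it.

Since $\eta_1\perp\eta_2$, the measures $(e_s)_\#\eta_1$ and $(e_s)_\#\eta_2$ are mutually singular for $0<s<1$. Both are concentrated in the $Cs$-neighbourhood $X^{Cs}$ of $X$. By (7),
$$m(X^{Cs})\ge2(1-s)^\alpha m(X),$$
which is false for small $s$.

Next we exclude a second partner $y$ with $\ell(x,y)=0$. Exhaust $\Gamma^+$ by compact sets $\Gamma_k$, and let $x$ be a density point of some $\mathrm{pr}_1\Gamma_k$. There are $(x_i,y_i)\in\Gamma_k$ with $x_i\to x$ and $x_i\ne x$, approaching within a narrow past timelike coordinate cone. Then
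$$\ell(x_i,y)\ge\ell(x_i,x)\ge c|x_i-x|.$$
Monotonicity and Lemma 2.1 give
$$c^q|x_i-x|^q\le\ell(x_i,y)^q\le\ell(x_i,y_i)^q-\ell(x,y_i)^q\le C|x_i-x|.$$
This is impossible because $q<1$, and (i) follows.

For (ii), use (T3). Apply (i) to $(\Gamma^+)_{t,r}$ for rational $r>t$, and its time reversal to $(\Gamma^+)_{r,t}$ for rational $r<t$. ∎

**Proof of Theorem 2.** Let $\pi,\pi'$ be optimal. By (T1), their average is concentrated on a $\sigma$-compact monotone set $\Gamma$. By Proposition 5.1(i), over almost all of $P=\mathrm{pr}_1\Gamma^+$ the set $\Gamma$ is the graph of a map $T$. The restrictions of $\pi$ and $\pi'$ to $\{\ell>0\}$ therefore both equal $(\mathrm{id},T)_\#(\mu_0|_P)$. This proves (i).

If $\pi$ is chronological, this restriction has mass one, so $\pi'=\pi$. Proposition 5.1(ii) shows that the optimal plan is unique, and that $e_t$ is essentially injective whenever $\mu_t\ll m$. Lemma 2.2 shows that the $q$-geodesic is unique.

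For the remaining claims, consider any plan $\eta$ on $\mathrm{Geo}(\Gamma)$, where $\Gamma\subset\{\ell>0\}$ is $\sigma$-compact and monotone, and suppose $(e_0)_\#\eta\ll m$. Up to a null set, partition $\Gamma$ into countably many Borel pieces such that:

- each piece lies in a compact rectangle contained in $\{\ell>0\}$;
- on each piece $\rho_0(x)$ is bounded, and so is $\rho_1(y)$ if this density exists.

The corresponding normalized restrictions $\eta^k$ are optimal by (T2). By uniqueness, they are the plans of Proposition 3.2. So (7) gives $\mu_t\ll m$ for $t<1$, completing (ii).

Suppose also $\mu_1\ll m$. Then every $e_t$ is essentially injective. If the $k$th piece has mass $p_k$, the density of $(e_t)_\#\eta^k$ at $\gamma_t$ is thus $\rho_t(\gamma_t)/p_k$, for $\eta^k$-a.e. $\gamma$. By injectivity and homogeneity, (8) for the plans $\eta^k$ is exactly (3).

In particular, $K\ell^2<(N-1)\pi^2$ almost surely. We have $\tau^t(\theta)\ge\sigma^t_{K\theta^2/N}$ [St, Lemma 1.2]. The function
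$$G_t(x,y,\kappa)=\log\big(\sigma_\kappa^{1-t}e^x+\sigma^t_\kappa e^y\big)$$
is convex on $\mathbb R^2\times(-\infty,\pi^2)$ [EKS, Lemma 2.11]. Its tangent plane at the origin gives
$$G_t(x,y,\kappa)\ge(1-t)x+ty+\tfrac12t(1-t)\kappa.\tag{14}$$
By (3),
$$-\tfrac1N\log\rho_t(\gamma_t)\ge G_t\Big(-\tfrac1N\log\rho_0(\gamma_0),\,-\tfrac1N\log\rho_1(\gamma_1),\,\tfrac KN\ell(\gamma_0,\gamma_1)^2\Big).$$
If $E_0,E_1$ are finite and $K\ell^2\in L^1(\pi)$, the right side has an integrable lower bound by (14). Jensen's inequality then gives (2).

By (T3), the same argument applies on every subinterval with finite endpoint entropies. If all $E_t$ are finite, the resulting inequalities say that $(e^{-E_t/N})''+\kappa e^{-E_t/N}\le0$ distributionally [EKS, Section 2.1]. This is (1). For compactly supported endpoints of finite entropy, $E_t$ is finite by (2) and compactness of $\operatorname{spt}\mu_t$. ∎

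**Proof of (a) ⇒ (b) in Theorem 1.** The optimal coupling and the $q$-geodesic are unique, and we have just proved (2) when $K\ell^2\in L^1(\pi)$. In the remaining case $K<0$ and $\kappa=-\infty$, so (2) is trivial. ∎

## 6. Producing chronological optimal couplings

The next lemma uses no curvature assumption. Its connectedness argument follows Kell and Suhr [KeS].

**Lemma 6.1.** *Let $\mu_0\ll m$ and $\mu_1$ have compact supports. Suppose that $X=\operatorname{spt}\mu_0$ is connected, that $\mu_0(\partial X)=0$, and that some coupling $\pi^0$ has support in $\{\ell>0\}$. Then every optimal coupling $\pi$ is chronological. Moreover, there are compact sets $\Gamma_k$ with $\pi(\Gamma_k)\to1$ such that the marginals of $\pi|_{\Gamma_k}/\pi(\Gamma_k)$ are $q$-separated.*

*Proof.* Let $\pi$ be concentrated on a $\sigma$-compact monotone set $\Gamma\subset\operatorname{int}X\times M$. A *chain* from $(x_0,y_0)\in\Gamma$ to $x$ is a sequence $(x_i,y_i)_{i=0}^k$ in $\Gamma$ with $x_{i+1}\ll y_i$, where $x_{k+1}=x$.

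*Chains reach all of $X$.* Fix any starting pair, and let $O$ be the open past set of points reached by chains. If $(x,y)\in\Gamma$ and $x\in O$, then $I^-(y)\subset O$, so $y\in\overline O$. Hence $\mu_0(O)\le\mu_1(\overline O)$.

On the other hand, $x\ll y\in\overline O$ implies $x\in O$. Therefore
$$\pi^0\big(O\times(M\setminus\overline O)\big)=\mu_0(O)-\mu_1(\overline O)\le0 ,$$
and this open set misses $\operatorname{spt}\pi^0$. It follows that
$$O\cap X=\mathrm{pr}_1\big(\operatorname{spt}\pi^0\cap(M\times\overline O)\big)$$
is closed as well as open in $X$. It is nonempty because $I^-(x_0)\subset O$ and $x_0\in\operatorname{int}X$. So $X\subset O$.

*A finite potential.* Fix $(x_0,y_0)\in\Gamma$ and use Rockafellar's construction:
$$u(x)=\sup\sum_{i=0}^k\big[c_1(x_i,y_i)-c_1(x_{i+1},y_i)\big].$$
The supremum is over all finite sequences in $\Gamma$ starting at $(x_0,y_0)$, with $x_{k+1}=x$. The function $u$ is Borel, being a countable supremum of upper semicontinuous functions. It is nonincreasing along future causal curves, and $u(x_0)=0$ by monotonicity of $\Gamma$. Appending a pair gives
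$$u(x')\ge u(x)+c_1(x,y)-c_1(x',y)\qquad\text{for }(x,y)\in\Gamma,\ x'\le y.\tag{15}$$

Chains from $(x_0,y_0)$ show that $u>-\infty$ on $X$. Chains to $x_0$, together with (15), show that $u<\infty$ on $\mathrm{pr}_1\Gamma$. Every point of $\operatorname{int}X$ has a point of $\mathrm{pr}_1\Gamma$ in its past. So $u$ is finite on $\operatorname{int}X$.

Put $w(y)=\ell(x,y)^q/q-u(x)$ for $(x,y)\in\Gamma$. By (15) this is well defined, and $u\oplus w\ge\ell^q/q$ on $\operatorname{int}X\times\mathrm{pr}_2\Gamma$.

*No null contact.* Apply Lebesgue's theorem on monotone functions along timelike coordinate lines. For a.e. $x\in\operatorname{int}X$, there is a future timelike coordinate vector $T$ with
$$u(x-\epsilon T)\le u(x)+O(\epsilon)\qquad(\epsilon\downarrow0).$$
Call such points regular. If $u(x)+w(y)=\ell(x,y)^q/q=0$, then
$$u(x-\epsilon T)-u(x)\ge\ell(x-\epsilon T,y)^q/q\ge c\,\epsilon^q,$$
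so $x$ is not regular. Hence $\pi$ is chronological.

By Lusin's theorem, choose compact $\Gamma_k\subset\Gamma$ with $\pi(\Gamma_k)\to1$, such that $\mathrm{pr}_1\Gamma_k$ consists of regular points and $u$ is continuous on it. By compactness, $w$ is continuous on $\mathrm{pr}_2\Gamma_k$. The functions $u,w$ give the required $q$-separation. ∎

**Proof of Theorem 3.** Let $\Phi_\epsilon$ be the flow of a smooth complete future timelike vector field. Let $\nu$ be the normalized restriction of $m$ to a compact connected smooth domain containing $\operatorname{spt}\mu_0$. Put
$$\mu_0^\epsilon=(1-\epsilon)\mu_0+\epsilon\nu,\qquad\mu_1^\epsilon=(\Phi_\epsilon)_\#\big((1-\epsilon)\mu_1+\epsilon\nu\big).$$
If $\bar\pi$ is optimal for $(\mu_0,\mu_1)$, the coupling
$$(\mathrm{id}\times\Phi_\epsilon)_\#\big((1-\epsilon)\bar\pi+\epsilon(\mathrm{id},\mathrm{id})_\#\nu\big)$$
has support in $\{\ell>0\}$. By Lemma 6.1, the perturbed pair is timelike dualizable. The same coupling shows that $\liminf\ell_q(\mu_0^\epsilon,\mu_1^\epsilon)\ge\ell_q(\mu_0,\mu_1)$.

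We also have $\limsup E(\mu_i^\epsilon)\le E(\mu_i)$. This follows from convexity of $E$ under mixtures, and from the locally uniform convergence to $1$ of the $m$-Jacobian of $\Phi_\epsilon$.

The optimal plans of the perturbed pairs satisfy (2), and are carried by a fixed $C^1$-precompact set. A subsequential limit $\eta$ is carried by maximizing causal Filippov geodesics, and its endpoint coupling is optimal. Inequality (2) passes to the limit, by lower semicontinuity of $E$ on compact sets and continuity of $\ell$ on $\{\ell\ge0\}$. ∎

## 7. Convexity implies the distributional bound

We now assume (c) and prove (SEC). This will complete the proof of Theorem 1.

**Lemma 7.1.** *Every $q$-separated pair with bounded densities has an optimal plan $\eta$ whose marginals satisfy (2) with $\pi=(e_0,e_1)_\#\eta$.*

*Proof.* Lift the geodesic in (c) at rational times, using Lemma 2.2. By lower semicontinuity, the marginals of the resulting plan satisfy (2) at all times. It remains to show that $\int\ell^2d\pi$ is the same for all optimal couplings.

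Let $\Sigma\subset\{\ell>0\}$ be the compact equality set of the separating functions $u,w$. For $\gamma\in\mathrm{Geo}(\Sigma)$, $x=\gamma_0$ and nearby $x'\in\operatorname{spt}\mu_0$, Lemma 2.1 gives
$$u(x')-u(x)\ge D_vL(\dot\gamma_0)(x'-x)-C|x'-x|^{3/2}.$$
Thus $u$ is Lipschitz on $\operatorname{spt}\mu_0$. At density points of the support where a Lipschitz extension is differentiable, $du=D_vL(\dot\gamma_0)$. So for $\mu_0$-a.e. $x$, the value $\ell(\gamma_0,\gamma_1)=|\dot\gamma_0|_g$ depends only on $x$. ∎

Work in a chart. Let $\phi$ be smooth, with $d\phi$ past timelike on an open set $\Omega$. Then
$$v=D_pH(x,d\phi)$$
is a locally Lipschitz future timelike field on $\Omega$. Write $\operatorname{div}_mv=\operatorname{tr}\nabla v-dV(v)$.

For a ball $B=B_r=B_r(x_0)\Subset\Omega$, put
$$\zeta=r^2-|x-x_0|^2,\qquad\rho=c\,\zeta_+^4,\qquad\mu=\rho m,\qquad f=\log\rho\ \text{ on }B,$$
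where $c$ makes $\mu$ a probability measure. Set $W=\operatorname{div}_mv+df(v)$. Note that $|W|\le C/\zeta\in L^2(\mu)$.

**Proposition 7.2.** *For all sufficiently small $r$, locally uniformly in $x_0$,*
$$\int\big[W^2+\nabla^2f(v,v)-Kg(v,v)\big]d\mu\ge\frac1N\Big(\int\operatorname{div}_mv\,d\mu\Big)^2.\tag{16}$$

*Proof. Step 1: choice of $r$.* By compactness of causal diamonds, and since $\le$ is a closed partial order, the diameter of $J(\overline B,\overline B)$ tends to zero with $r$. By (4), $|x-x_0|^2$ is convex along geodesics near $x_0$. So for small $r$, a curve in $\mathrm{Geo}$ with endpoints in a concentric sub-ball of $B$ stays in that sub-ball.

In coordinates, $-\partial^2f\ge8I/\zeta$ and $|\partial f|\le8r/\zeta$. The Christoffel symbols are bounded, so $-\nabla^2f\ge(8-Cr)I/\zeta$. For small $r$, therefore,
$$Q:=Kg-\nabla^2f\ge0\quad\text{a.e. on }B,\tag{17}$$
as a quadratic form on all vectors. Both smallness conditions are locally uniform in $x_0$. Fix such an $r$.

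*Step 2: test pairs.* Let $\epsilon\downarrow0$, and let $\mu^\epsilon$ be the normalized restriction of $\mu$ to $B_{r-\sqrt\epsilon}$. Define
$$T_0(x)=x-\tfrac\epsilon2v(x),\qquad T_1(x)=x+\tfrac\epsilon2v(x),\qquad\mu_i=(T_i)_\#\mu^\epsilon .$$
The maps $T_i$ are bi-Lipschitz, and
$$B_{r-2\sqrt\epsilon}\subset T_i(B_{r-\sqrt\epsilon})\Subset B,\qquad\mu(B\setminus B_{r-2\sqrt\epsilon})=O(\epsilon^{5/2}).$$

Let $\mathcal H(\nu)=E(\nu)-\int f\,d\nu\ge0$ be the entropy relative to $\mu$. Let $\mathcal J_i$ be the Jacobian of $T_i$ with respect to $\mu$. On $B_{r-\sqrt\epsilon}$ we have $|\log\mathcal J_i|\le C\epsilon/\zeta\le C\sqrt\epsilon$, and $2\epsilon^{-1}\log\mathcal J_i\to\mp W$ almost everywhere. The inclusions above give $\int(\mathcal J_i-1)\,d\mu^\epsilon=O(\epsilon^{5/2})$. By change of variables and dominated convergence,
$$\mathcal H(\mu_i)=\int(\mathcal J_i-1-\log\mathcal J_i)\,d\mu^\epsilon+O(\epsilon^{5/2})=\frac{\epsilon^2}8\int W^2d\mu+o(\epsilon^2).\tag{18}$$
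Dominated convergence and integration by parts also give
$$\begin{aligned}E(\mu_1)-E(\mu_0)&=\epsilon\int df(v)\,d\mu+o(\epsilon)=-\epsilon\int\operatorname{div}_mv\,d\mu+o(\epsilon),\\ \int\phi\,d(\mu_1-\mu_0)&=\epsilon\int d\phi(v)\,d\mu+o(\epsilon).\end{aligned}\tag{19}$$
The coordinate segment from $T_0x$ to $T_1x$ shows that $\ell(T_0x,T_1x)\ge\epsilon|v(x)|_g-C\epsilon^2>0$. Hence
$$\epsilon^{-q}\ell_q(\mu_0,\mu_1)^q\ge\int|v|_g^q\,d\mu-o(1).\tag{20}$$

Lemma 6.1 applies to $(\mu_0,\mu_1)$. For fixed $\epsilon$, the $q$-separated pairs it provides have uniformly bounded densities, converging in $L^1$ to those of $\mu_0,\mu_1$. Their entropies converge, and so do the costs of the restricted couplings. Replace $(\mu_0,\mu_1)$ by one of these pairs, close enough that (18)–(20) remain true. Let $\eta$ be its plan from Lemma 7.1, with marginals $\mu_t$.

*Step 3: consequences of convexity.* Put
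$$\mathcal D_t=(1-t)E_0+tE_1-E_t-\tfrac K2t(1-t)\int\ell^2d\pi .$$
By (2) and (14), $\mathcal D_t\ge0$. At the midpoint we have
$$G_{1/2}(x,y,\kappa)=\tfrac{x+y}2+\log\cosh\tfrac{x-y}2+G_{1/2}(0,0,\kappa).$$
Applying (14) to the last term, and then (19), gives the sharper bound
$$2\mathcal D_{1/2}\ge2N\log\cosh\frac{E_1-E_0}{2N}=\frac{\epsilon^2}{4N}\Big(\int\operatorname{div}_mv\,d\mu\Big)^2+o(\epsilon^2).\tag{21}$$

All $\mu_t$ have finite entropy, so they are absolutely continuous. By Rademacher's and Fubini's theorems, (6) holds for $\eta$-a.e. curve. Thus $(f\circ\gamma)''=\nabla^2f(\dot\gamma,\dot\gamma)$ almost everywhere. By Step 1, the curves stay in a compact subset of $B$. Integrating twice in time, we obtain the identity
$$\mathcal D_t+\mathcal H(\mu_t)+\int\!\!\int_0^1(\min\{s,t\}-st)\,Q(\dot\gamma_s,\dot\gamma_s)\,ds\,d\eta=(1-t)\mathcal H(\mu_0)+t\mathcal H(\mu_1).\tag{22}$$
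All three terms on the left are nonnegative. By (18), $\mathcal H(\mu_t)=O(\epsilon^2)$. Pinsker's inequality shows that $\mu_t\to\mu$ in total variation, uniformly in $t$.

*Step 4: convergence of velocities.* For future causal $\xi$, consider
$$F(x,\xi)=L(x,\xi)+H(x,d\phi)-d\phi(\xi).$$
This is convex in $\xi$, with minimum $0$ and positive definite Hessian at $\xi=v(x)$. Hence $F\ge c\min\{|\xi-v(x)|^2,1\}$, uniformly on $\overline B$. Moreover,
$$\int\!\!\int_0^1F(\gamma_s,\dot\gamma_s/\epsilon)\,ds\,d\eta=-\frac{\ell_q(\mu_0,\mu_1)^q}{q\,\epsilon^q}+\int_0^1\!\!\int H(x,d\phi)\,d\mu_s\,ds-\frac1\epsilon\int\phi\,d(\mu_1-\mu_0).$$
By (19), (20) and Step 3, the right side is at most $\int F(x,v)\,d\mu+o(1)=o(1)$. Thus $\dot\gamma_s/\epsilon-v(\gamma_s)\to0$ in probability under $\eta\otimes ds$.

The form $Q$ is nonnegative and locally bounded in $B$. Restrict to the event that $\gamma_s$ lies in a fixed compact subset of $B$ and $|\dot\gamma_s/\epsilon-v(\gamma_s)|\le\delta$. Use total variation convergence, then let $\delta\to0$ and exhaust $B$. This gives
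$$\liminf_{\epsilon\to0}\epsilon^{-2}\int\!\!\int_0^1\min\{s,1-s\}\,Q(\dot\gamma_s,\dot\gamma_s)\,ds\,d\eta\ge\frac14\int Q(v,v)\,d\mu.\tag{23}$$

Finally, take $t=\frac12$ in (22), multiply by $8/\epsilon^2$, and discard $\mathcal H(\mu_{1/2})\ge0$. By (18), (21) and (23),
$$\frac1N\Big(\int\operatorname{div}_mv\,d\mu\Big)^2+\int Q(v,v)\,d\mu\le\int W^2d\mu ,$$
which is (16). ∎

**Proof of (c) ⇒ (a) in Theorem 1.** For smooth data, the Ricci identity gives
$$\operatorname{div}_m(\nabla_vv)-v(\operatorname{div}_mv)=\operatorname{tr}\big((\nabla v)^2\big)+(\mathrm{Ric}+\nabla^2V)(v,v).$$
Multiplying by $\rho$ and integrating by parts, we get
$$\begin{aligned}&\int\big[\rho(\operatorname{div}_mv)^2+2\,d\rho(v)\operatorname{div}_mv+\nabla^2\rho(v,v)\big]dm\\&\qquad=\Big\langle\operatorname{tr}\big((\nabla v)^2\big)+(\mathrm{Ric}+\nabla^2V)(v,v),\ \rho\,\omega\Big\rangle.\end{aligned}\tag{24}$$
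After one integration by parts on the right, both sides involve only $g,V,v$ and their first derivatives, besides the fixed $C^3$ function $\rho$. Mollification and dominated convergence therefore extend (24) to our Lipschitz data. The left side of (24) equals $\int[W^2+\nabla^2f(v,v)]\,d\mu$.

Let $\theta_r$ be the kernel of integral one proportional to $(r^2-|x|^2)_+^4$. Put
$$\mathcal T=\omega\Big[\operatorname{tr}\big((\nabla v)^2\big)+(\mathrm{Ric}+\nabla^2V-Kg)(v,v)\Big].$$
By (16) and (24), on each compact subset of $\Omega$ and for small $r$,
$$\mathcal T*\theta_r\ge\frac{\big((\omega\operatorname{div}_mv)*\theta_r\big)^2}{N\,(\omega*\theta_r)} .$$
Letting $r\to0$, we obtain the distributional inequality
$$S(v,v)+\Psi\ge0,\qquad\Psi=\operatorname{tr}\big((\nabla v)^2\big)+\frac{dV(v)^2}{N-n}-\frac{(\operatorname{div}_mv)^2}N\in L^\infty_{\rm loc}.\tag{25}$$

In particular, $S(v,v)$ is a Radon measure. Near any point, choose finitely many linear functions $\phi$ whose tensors $v\otimes v$ form a frame of the symmetric tensors. The components of $S$ are Lipschitz combinations of the corresponding $S(v,v)$, so they are Radon measures too. Here multiplication by a Lipschitz function has the same meaning for measures as in $W^{-1,\infty}_{\rm loc}$, because its mollifications converge both locally uniformly and in $W^{1,1}_{\rm loc}$.

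Write $S=S^a\,dx+S^s\lambda$, where $\lambda\ge0$ is singular with respect to $dx$. Apply (25) to the countably many polynomials $\phi$ of degree at most two with rational coefficients, each on the open set where $d\phi$ is past timelike.

The singular part of (25) shows that, at $\lambda$-a.e. point, $S^s(\xi,\xi)\ge0$ for a dense set of future timelike $\xi$. By continuity this holds for all timelike $\xi$.

The absolutely continuous part gives $S^a(v,v)+\Psi\ge0$ for all these polynomials, at almost every point $x$ where $g$ and $V$ are differentiable. At such a point the expression is continuous in the 2-jet of $\phi$. So the inequality holds for every 2-jet with past timelike differential.

Given a future timelike $\xi\in T_xM$, choose $d\phi(x)=D_vL(x,\xi)$, so that $v(x)=\xi$. Since $\nabla v=D_p^2H\circ\nabla^2\phi$ at $x$, we can choose the second derivatives of $\phi$ so that
$$\nabla v(x)=-\frac{dV(\xi)}{N-n}\,\mathrm{Id},$$
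or $\nabla v(x)=0$ if $N=n$. In both cases $\Psi(x)=0$. Indeed, for $N>n$,
$$\Psi(x)=dV(\xi)^2\,\frac{n+(N-n)-N}{(N-n)^2}=0 .$$
Thus $S^a(\xi,\xi)\ge0$. Both parts of $S$ are nonnegative on timelike vectors, which proves (SEC). ∎

## References

[BB+] T. Beran, M. Braun, M. Calisti, N. Gigli, R. J. McCann, A. Ohanyan, F. Rott, C. Sämann, *A nonlinear d'Alembert comparison theorem and causal differential calculus on metric measure spacetimes*, arXiv:2408.15968.

[BGMS] M. Beiglböck, M. Goldstern, G. Maresch, W. Schachermayer, *Optimal and better transport plans*, J. Funct. Anal. 256 (2009).

[BPP] J. Bertrand, A. Pratelli, M. Puel, *Kantorovich potentials and continuity of total cost for relativistic cost functions*, J. Math. Pures Appl. 110 (2018).

[Br] M. Braun, *Rényi's entropy on Lorentzian spaces. Timelike curvature-dimension conditions*, J. Math. Pures Appl. 177 (2023).

[BC] M. Braun, M. Calisti, *Timelike Ricci bounds for low regularity spacetimes by optimal transport*, Commun. Contemp. Math. (2024).

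[BG+] M. Braun, N. Gigli, R. J. McCann, A. Ohanyan, C. Sämann, *An elliptic proof of the splitting theorems from Lorentzian geometry*, preprint (2024).

[BO] M. Braun, S. Ohta, *Optimal transport and timelike lower Ricci curvature bounds on Finsler spacetimes*, Trans. Amer. Math. Soc. 377 (2024).

[BS] M. Braun, M. Sálamo Candal, *Comparison theory for Lipschitz spacetimes*, arXiv:2603.24195.

[CG+] M. Calisti, M. Graf, E. Hafemann, M. Kunzinger, R. Steinbauer, *Hawking's singularity theorem for Lipschitz Lorentzian metrics*, Comm. Math. Phys. (2025).

[CH] F. Cavalletti, M. Huesmann, *Existence and uniqueness of optimal transport maps*, Ann. Inst. H. Poincaré Anal. Non Linéaire 32 (2015).

[CM] F. Cavalletti, A. Mondino, *Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications*, Camb. J. Math. 12 (2024).

[ChG] P. T. Chruściel, J. D. E. Grant, *On Lorentzian causality with continuous metrics*, Class. Quantum Grav. 29 (2012).

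[CD] G. Crippa, C. De Lellis, *Estimates and regularity results for the DiPerna–Lions flow*, J. Reine Angew. Math. 616 (2008).

[EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).

[Gi] N. Gigli, *Optimal maps in non branching spaces with Ricci curvature bounded from below*, Geom. Funct. Anal. 22 (2012).

[GM] N. Gigli, S. Mosconi, *The abstract Lewy–Stampacchia inequality and applications*, J. Math. Pures Appl. 104 (2015).

[KeS] M. Kell, S. Suhr, *On the existence of dual solutions for Lorentzian cost functions*, arXiv:1808.04393.

[KS] M. Kunzinger, C. Sämann, *Lorentzian length spaces*, Ann. Global Anal. Geom. 54 (2018).

[LLS] C. Lange, A. Lytchak, C. Sämann, *Lorentz meets Lipschitz*, Adv. Theor. Math. Phys. 25 (2021); arXiv:2009.08834.

[Mc] R. J. McCann, *Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity*, Camb. J. Math. 8 (2020); arXiv:1808.01536.

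[MR] A. Mondino, V. Ryborz, *On the equivalence of distributional and synthetic Ricci curvature lower bounds*, J. Funct. Anal. (2025).

[MRS] A. Mondino, V. Ryborz, C. Sämann, *Stability of synthetic timelike Ricci bounds under $C^0$-limits and applications to impulsive gravitational waves*, arXiv:2605.03172.

[MS] A. Mondino, S. Suhr, *An optimal transport formulation of the Einstein equations of general relativity*, J. Eur. Math. Soc. 25 (2023).

[Sä] C. Sämann, *Global hyperbolicity for spacetimes with continuous metrics*, Ann. Henri Poincaré 17 (2016).

[St] K.-T. Sturm, *On the geometry of metric measure spaces. II*, Acta Math. 196 (2006).

[Vi] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
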